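# The zero sets of the Dirichlet space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a geometric characterization of the zero sets of the Dirichlet space. Count the points of a sequence in each dyadic Whitney box, and insert these integers into an explicit rational recursion on the dyadic tree. The sequence is a zero set if and only if the output stays bounded. The same recursion characterizes inner factors and boundary zero sets. We prove these results for all the Besov spaces $B_p(s)$ and the Möbius invariant spaces $Q^p_s$, with $1<p<\infty$ and $0\le s<1$.

## 1. Introduction

Fix $1<p<\infty$ and $0\le s<1$. The space $B_p(s)$ consists of the analytic functions on the unit disc $\mathbb D$ with
$$\int_{\mathbb D}|f'(z)|^p(1-|z|^2)^{p-2+s}\,dA(z)<\infty .$$
The Dirichlet space is $\mathcal D=B_2(0)$. A function belongs to $Q^p_s$ if the same integral over the Carleson box of each arc $R$ is $O(|R|^s)$. It suffices to test dyadic arcs. Thus $Q^p_s\subseteq B_p(s)$ and $Q^p_0=B_p(0)$.

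A sequence $Z=(a_k)$ in $\mathbb D$ is a *zero set* for a space if some $f\not\equiv0$ in the space vanishes on $Z$, counting multiplicities. The problem of describing the zero sets of $\mathcal D$ goes back to Carleson [8] in 1952. See [12, Chapter 4] for an account.

### Previous results

Improving on [8], Shapiro and Shields [21] proved that $\sum_k1/|\log(1-|a_k|)|<\infty$ is sufficient. Nagel, Rudin and Shapiro [18] showed that no weaker condition on the moduli suffices; see also [20]. A Blaschke sequence is also a zero set if its radial projections lie in a Carleson set; see [22, 6]. Further sufficient conditions appear in [15] and, for $B_2(s)$, in [19]. Hartz and Richter [13] studied which inner functions are factors of Dirichlet functions. They found zero sets that are not unions of sequences of the two classical types.

The known necessary and sufficient conditions are of Hilbert space type. The most recent is due to Borichev, El-Fallah and Kellay [7]: $Z$ is a zero set for $\mathcal D$ if and only if $\sum_k 1/K_{k-1}(a_k,a_k)<\infty$. Here $K_k$ is the reproducing kernel of the weighted Dirichlet space $\mathcal D(|\varphi_k|^2dm)$, and $\varphi_k$ is the extremal function for the first $k$ zeros. To my knowledge, no geometric characterization was known for any pair $(p,s)$.

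For zeros on the circle $\mathbb T$, there are sufficient conditions for uniqueness due to Carleson [9], Khavin and Maz'ya, and Kellay (see [14]). There is also an implicit characterization due to Malliavin [16].

### New results

Let $m$ be normalized arc length, and write $|I|=m(I)$. Let $\mathcal T$ be the tree of half-open dyadic arcs of $\mathbb T$, and $\mathcal T_N$ the set of those of length $2^{-N}$. We write $\hat J$ for the parent of $J$, $\operatorname{ch}(I)$ for the two halves of $I$, and $I_N(\zeta)$ for the arc of $\mathcal T_N$ containing $\zeta$. All arcs below are dyadic. The Whitney boxes
$$T_I=\{r\zeta:\ \zeta\in I,\ 1-|I|\le r<1-|I|/2\}$$
partition $\mathbb D$. Put
$$\kappa=2^{1-s}-1,\qquad \psi(x)=\frac{x}{(1+x^{1/(p-1)})^{p-1}}=\min_{0\le r\le1}\big[(1-r)^p+r^px\big].$$
The function $\psi$ is increasing and concave on $[0,\infty)$, and $0\le\psi(x)\le\min(1,x)$.

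**Theorem 1.** *Let $Z$ be a sequence with no accumulation point in $\mathbb D$, and let $n_I$ be the number of its terms in $T_I$. Set $x^N_I=0$ for $I\in\mathcal T_N$, and compute $x^N_I$ on the longer arcs by the rule*
$$x_I=n_I+\frac12\sum_{J\in\operatorname{ch}(I)}\Big(x_J+\frac{x_J}{1+x_J}\Big).$$
*Then $Z$ is a zero set for $\mathcal D$ if and only if $\sup_Nx^N_{\mathbb T}<\infty$.*

*The same statement holds for $B_p(s)$ and for $Q^p_s$, with the rule*
$$x_I=n_I+\frac12\sum_{J\in\operatorname{ch}(I)}\big(x_J+\kappa\,\psi(x_J)\big).\tag{1}$$

Multiplying (1) by $|I|$ and summing gives, for any starting values on $\mathcal T_N$,
$$x_{\mathbb T}=\sum_{|I|>2^{-N}}n_I|I|+\sum_{I\in\mathcal T_N}x_I|I|+\kappa\sum_{2^{-N}\le|I|<1}\psi(x_I)\,|I|.\tag{2}$$
So the criterion adds to the Blaschke sum a Carleson entropy sum, in which the arc $I$ has weight $\psi(x_I)\in[0,1]$.

We prove more. Let $\Theta$ be an inner function with singular measure $\nu$ and with $n_I$ zeros in $T_I$. Put
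$$\mu_I=\nu(I)+\sum_{J\subseteq I}n_J|J|.$$
For an arbitrary set $E\subseteq\mathbb T$, put
$$c_I(E)=\inf\Big\{\sum_{J\subsetneq I}\frac{|J|^s}{|I|^s}\,d_J^p:\ d\ge0,\ \sum_{\zeta\in J\subsetneq I}d_J\ge1\text{ for all }\zeta\in E\cap I\Big\}\in[0,2].$$
This is the usual dyadic form of the Bessel capacity of $E\cap I$, rescaled to unit size [4, 2]. For $\mathcal D$ the corresponding kernel is logarithmic. Let $X^N_I$ be the solution of (1) with starting values
$$X^N_I=\mu_I/|I|+c_I(E),\qquad I\in\mathcal T_N .$$

Set $\sigma=(1-s)/p\in(0,1)$ and $\gamma=2^{-\sigma}\in(\frac12,1)$, so that $2^{-s}\gamma^p=\frac12$. Call $g:\mathcal T\to(0,1]$ *admissible* if
$$g_{\mathbb T}=1,\qquad \gamma\, g_{\hat J}\le g_J\le g_{\hat J}\quad(J\ne\mathbb T).$$
For such $g$, write $w_I=|I|^sg_I^p$ and $\rho_I=w_I/|I|$. The bound $g_J\ge\gamma g_{\hat J}$ says exactly that $\rho_J\ge\rho_{\hat J}$. Hence the monotone limits $g(\zeta)=\lim_N g_{I_N(\zeta)}$ and $\rho(\zeta)=\lim_N\rho_{I_N(\zeta)}\le\infty$ exist. Define the energy
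$$\mathcal E(g)=\sum_{J\ne\mathbb T}|J|^s(g_{\hat J}-g_J)^p+\sum_In_Iw_I+\int_{\mathbb T}\rho\,d\nu .\tag{3}$$

**Theorem 2.** *For every inner function $\Theta$ and every set $E\subseteq\mathbb T$, the following are equivalent.*

(a) *Some $f\in B_p(s)$, $f\not\equiv0$, has inner factor divisible by $\Theta$ and radial limit $0$ at every point of $E$.*

(b) $\sup_NX^N_{\mathbb T}<\infty$.

(c) *There is an admissible $g$ with $\mathcal E(g)<\infty$ and $g(\zeta)=0$ for all $\zeta\in E$.*

(d) *There is an outer function $F$ with $|F|\le1$ such that $\Theta F\in Q^p_s$ and $\lim_{\mathbb D\ni z\to\zeta}F(z)=0$ for all $\zeta\in E$.*

Taking $E=\emptyset$ describes all inner factors. Taking $\Theta=1$ describes all boundary uniqueness sets. In particular, $B_p(s)$ and $H^\infty\cap Q^p_s$ have the same zero sets. For $p=2$ this last fact was known from the Pick property [17].

Let $\mathcal Z(p,s)$ be the family of zero sets of $B_p(s)$. The spaces $Q^p_s$ are not totally ordered by inclusion [3, Theorem 2.6], but their families of zero sets are.

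**Corollary 3.** *$\mathcal Z(p_1,s_1)\subseteq\mathcal Z(p_2,s_2)$ if and only if $s_1<s_2$, or $s_1=s_2$ and $p_1\le p_2$.*

### Method

The starting point is the argument by which Bao and Pau show that certain multiplier spaces are trivial [3, Lemma 3.4 and §3.4]. In the spirit of Carleson's formula [10], each zero $a$ of a suitable Blaschke product $B$ costs about $P[|f|](a)^p(1-|a|)^s$ in the energy of $fB$, where $P$ is the Poisson integral. Many zeros therefore force $|f|$ to decay. Bao and Pau then use tangential limits to conclude that $f=0$.

We keep their cost, which is the middle term of (3), and determine exactly how much decay a nonzero function can afford. The new point is that analyticity amounts to the single constraint $g_J\ge\gamma g_{\hat J}$.

Tree models for Besov spaces come from [1], and Poisson oscillation norms from [11, 5]. Exponentiating a sum of Cauchy kernels is a classical device for Carleson sets. The proofs use only standard $H^1$ theory, differentiation of measures, and Mazur's lemma.

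## 2. Preliminaries

Implied constants depend only on $p$ and $s$ unless stated otherwise. Let $\ell^p_s$ be the space of sequences on $\mathcal T$ with $\|y\|^p=\sum_I|I|^s|y_I|^p<\infty$. Let $z_I\in T_I$ be $1-|I|$ times the midpoint of $I$.

Let $\mathcal N(I)$ be the set of arcs $K$ with $|K|\ge|I|$ that equal, or are adjacent to, the arc of length $|K|$ containing $I$. It contains at most three arcs of each length and is closed under taking parents.

For $z\in T_I$ and $a\in T_J$ we have $|1-\bar az|\approx|I|+|J|+\operatorname{dist}(I,J)$. Consequently, for such $z,a$ and for $\zeta\in\mathbb T$,
$$\frac1{|1-\bar az|^2}\lesssim\sum_{K\in\mathcal N(I),\,K\supseteq J}\frac1{|K|^2},\qquad \frac1{|1-\bar\zeta z|^2}\lesssim\sum_{K\in\mathcal N(I),\,K\ni\zeta}\frac1{|K|^2}.\tag{4}$$
Indeed, the smallest $K\in\mathcal N(I)$ containing $J$ satisfies $K=J$, or $|K|=|I|$, or $\operatorname{dist}(I,J)\gtrsim|K|$. The second estimate follows in the same way.

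**Lemma 4.** *The operators*
$$(\mathsf Dy)_K=\sum_{J\subseteq K}\frac{|J|}{|K|}\,y_J,\qquad(\mathsf Uy)_I=\sum_{K\in\mathcal N(I)}\frac{|I|}{|K|}\,y_K$$
*are bounded on $\ell^p_s$.*

*Proof.* Consider the part of each operator in which the two lengths differ by the factor $2^k$. For $\mathsf D$, Jensen's inequality bounds its norm by $2^{-k\sigma}$. For $\mathsf U$, each $I$ involves at most three arcs $K$, and each $K$ occurs for at most $3\cdot2^k$ arcs $I$. This bounds the norm by $3\cdot2^{-k(1-\sigma)}$. Sum over $k\ge0$. ∎

Write $P_z(\zeta)=(1-|z|^2)/|\zeta-z|^2$. The next lemma is a dyadic form of an estimate from [11, 5].

**Lemma 5.** *If $f\in B_p(s)$, then $f\in H^1$, and the sequence*
$$\Omega_I=\int_{\mathbb T}|f-f(z_I)|\,P_{z_I}\,dm$$
*belongs to $\ell^p_s$. Moreover $|f(z)-f(z_I)|\lesssim\Omega_I$ for $z\in\overline{T_I}$.*

*Proof.* Put $\delta_J=|J|\sup_{T_J}|f'|$. The $|J|/4$-neighbourhoods of the boxes $T_J$ have bounded overlap. Subharmonicity of $|f'|^p$ therefore gives $\delta\in\ell^p_s$.

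The oscillation of $f$ on $\overline{T_J}$ is $\lesssim\delta_J$. So for $\zeta\in K$ and $1-|K|\le r<1$,
$$|f(r\zeta)-f(z_K)|\lesssim\sum_{\zeta\in J\subseteq K}\delta_J .$$
The mean of the right side over $K$ is $(\mathsf D\delta)_K<\infty$. Thus $f\in H^1$ and $|K|^{-1}\int_K|f-f(z_K)|\,dm\lesssim(\mathsf D\delta)_K$.

For $K\in\mathcal N(I)$, a chain of touching boxes gives
$$|f(z_K)-f(z_I)|\lesssim\delta_K+\sum_{L\supseteq I,\ |L|\le|K|}\delta_L.$$
Using (4), $\delta\le\mathsf D\delta$, and a geometric sum, we get
$$\Omega_I\lesssim\sum_{K\in\mathcal N(I)}\frac{|I|}{|K|}\Big((\mathsf D\delta)_K+\sum_{L\supseteq I,\ |L|\le|K|}\delta_L\Big)\lesssim(\mathsf U\mathsf D\delta)_I .$$
Lemma 4 gives $\Omega\in\ell^p_s$. The last assertion holds because $P_z\lesssim P_{z_I}$ for $z\in\overline{T_I}$. ∎

An admissible $g$ is determined by the numbers
$$t_J=g_J/g_{\hat J}\in[\gamma,1],\qquad b_J=1-t_J,$$
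and the $t_J$ can be chosen freely. We set $b_{\mathbb T}=0$.

**Lemma 6.** *Let $g$ be admissible with $\mathcal E(g)<\infty$, and let $0\le d\in\ell^p_s$. There is an admissible $\tilde g\le g$ with $\mathcal E(\tilde g)<\infty$ such that $\tilde g(\zeta)=0$ whenever $\sum_{J\ni\zeta}d_J=\infty$.*

*Proof.* For $J\ne\mathbb T$ take $\tilde b_J=\min(b_J+d_J,1-\gamma)$. Then $\tilde g\le g$ and $\tilde g_{\hat J}-\tilde g_J\le(g_{\hat J}-g_J)+d_J$, so the energy is finite. If $\sum_{J\ni\zeta}d_J=\infty$, then $\sum_{J\ni\zeta}\tilde b_J=\infty$, and so $\tilde g(\zeta)=0$. ∎

## 3. Proof that (a) implies (c)

Let $f$ be as in (a). Define
$$G_I=\exp\Big(\frac1{|I|}\int_I\log|f|\,dm\Big),\qquad q_I=\frac{\mu_I}{|I|},\qquad u_I=G_Ie^{-q_I}.$$
Multiply $f$ by a constant so that $u_{\mathbb T}=1$. Since $\mu_I=n_I|I|+\sum_{J\in\operatorname{ch}(I)}\mu_J$, we have
$$\frac12\sum_{J\in\operatorname{ch}(I)}\log\frac{u_J}{u_I}=n_I.\tag{5}$$

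**Lemma 7.** *Both $u_I$ and $G_I$ differ from $|f(z_I)|$ by $O(\Omega_I)$.*

*Proof.* Put $a=|f(z_I)|$, and note that $P_{z_I}\gtrsim1/|I|$ on $I$. If $a\le\Omega_I$, then
$$0<u_I\le G_I\le\frac1{|I|}\int_I|f|\,dm\lesssim\Omega_I,$$
and we are done.

Suppose $a>\Omega_I$, and put $H=\log(|f|/a)$ on $\mathbb T$. Since $\log^+x\le|x-1|$, we have $\int H^+P_{z_I}\,dm\le\Omega_I/a$. Jensen's inequality for $f/\Theta\in H^1$ gives $-\log|\Theta(z_I)|\le\int HP_{z_I}\,dm$. Therefore
$$\int|H|P_{z_I}\,dm+\log\frac1{|\Theta(z_I)|}\le\frac{2\Omega_I}{a}.$$
If $(a_k)$ are the zeros of $\Theta$, then
$$\log\frac1{|\Theta(z_I)|}\ge\frac12\sum_k\frac{(1-|a_k|^2)(1-|z_I|^2)}{|1-\bar a_kz_I|^2}+\int P_{z_I}\,d\nu\gtrsim q_I .$$
Hence $|\log(G_I/a)|+q_I\lesssim\Omega_I/a<1$. Exponentiating proves the lemma. ∎

By Lemmas 5 and 7, $|u_J-u_I|\lesssim\Omega_I+\Omega_J$ for $J\in\operatorname{ch}(I)$. So the numbers
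$$\varepsilon_I=|I|^s\sum_{J\in\operatorname{ch}(I)}|u_J-u_I|^p$$
have a finite sum.

The sequence $u$ may decay too fast to be admissible, so we slow it down. Put
$$h_{\mathbb T}=1,\qquad h_J=\max(u_J,\gamma h_{\hat J}).$$
Say that $I$ *lags* if $h_I>u_I$. Let $\chi_I$ be $1$ if $I$ lags and $0$ otherwise. With $\tau=\log(1/\gamma)$, put
$$W_I=|I|^sh_I^p,\qquad L_I=\log(h_I/u_I)\ge0,\qquad\Pi_I=W_I\big(L_I+(1+\tau)\chi_I\big).$$
If a child $J$ of $I$ lags, then $h_J=\gamma h_I$, and so $W_J=W_I/2$. If it does not lag, then $L_J=\chi_J=0$. In both cases
$$\Pi_J=\tfrac12W_I\big(L_J+(1+\tau)\chi_J\big).\tag{6}$$

**Lemma 8.** *For every arc $I$,*
$$W_I(n_I+\tau\chi_I)\le\Pi_I-\sum_{J\in\operatorname{ch}(I)}\Pi_J+C\varepsilon_I .$$

*Proof.* Suppose first that $I$ lags. By (5) and (6),
$$\Pi_I-\sum_J\Pi_J=W_I\Big(n_I+\frac12\sum_J\beta_J\Big),\qquad\beta_J=\log\frac{h_I}{h_J}+(1+\tau)(1-\chi_J).$$
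It suffices to show that $W_I\beta_J\ge\tau W_I-\varepsilon_I$. If $J$ lags, then $\beta_J=\tau$. Otherwise $\beta_J=\tau+1-\log\lambda$, where $\lambda=u_J/h_I$. For $\lambda\le e$ this is at least $\tau$. For $\lambda>e$ we use $h_I\ge u_I$ to get
$$W_I\log\lambda\le W_I(\lambda-1)^p=|I|^s(u_J-h_I)^p\le\varepsilon_I .$$

Now suppose that $I$ does not lag. Then $\Pi_I=0$, and we must show that $W_In_I+\sum_J\Pi_J\lesssim\varepsilon_I$. With $\lambda_J=u_J/u_I$ we have $\varepsilon_I=W_I\sum_J|\lambda_J-1|^p$.

By (5), some child has $\lambda_J\ge e^{n_I}$. Since $n_I$ is a nonnegative integer, $(e^{n_I}-1)^p\ge n_I$. Thus $W_In_I\le\varepsilon_I$.

If a child $J$ lags, then $\lambda_J<\gamma$, so $W_I\le(1-\gamma)^{-p}\varepsilon_I$. If $J'$ is the other child, (5) also gives
$$L_J=\log(\gamma/\lambda_J)\le\log\lambda_{J'}\le1+|\lambda_{J'}-1|^p .$$
By (6), $\Pi_J\lesssim\varepsilon_I$. ∎

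Sum Lemma 8 over $|I|>2^{-N}$. Since $\Pi_{\mathbb T}=0$, the sum telescopes and gives
$$\sum_IW_I(n_I+\chi_I)<\infty,\qquad\sup_N\sum_{I\in\mathcal T_N}\Pi_I<\infty .\tag{7}$$

Define $g_I=\min_{K\supseteq I}h_K$. Then $g$ is admissible, $w_I\le W_I$, and
$$g_{\hat J}-g_J\le(h_{\hat J}-h_J)^+\le\chi_{\hat J}h_{\hat J}+|u_{\hat J}-u_J| .$$
By (7) and $\sum\varepsilon_I<\infty$, the first two terms of $\mathcal E(g)$ are finite.

For the third term, consider an arc with $q_I\ge1$. If $q_I\le2L_I$, then $W_Iq_I\le2\Pi_I$. Otherwise
$$G_I-u_I\ge G_I-h_I=h_I(e^{q_I-L_I}-1)\ge h_Iq_I/2,$$
so $W_Iq_I\le W_Iq_I^p\lesssim|I|^s\Omega_I^p$ by Lemma 7. Since $\rho_I\nu(I)\le W_Iq_I$, it follows that
$$\sup_N\sum_{I\in\mathcal T_N,\ q_I\ge1}\rho_I\,\nu(I)<\infty .$$
As $\nu$ is singular, $q_{I_N(\zeta)}\to\infty$ for $\nu$-almost every $\zeta$. Fatou's lemma gives $\int\rho\,d\nu<\infty$. Thus $\mathcal E(g)<\infty$.

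Finally, let $\zeta\in E$ and $I_N=I_N(\zeta)$. If $\sum_N\Omega_{I_N}<\infty$, then
$$u_{I_N}\le|f((1-2^{-N})\zeta)|+C\Omega_{I_N}\to0 .$$
Hence $h_{I_N}=\max_{k\le N}\gamma^{N-k}u_{I_k}\to0$, and $g(\zeta)=0$. Lemma 6 with $d=\Omega$ takes care of the remaining points of $E$. This proves (c). ∎

## 4. Proof that (c) implies (d)

Let $g$ be as in (c). In this section constants may also depend on $\mathcal E(g)$.

### Step 1. Controlling the local energy

Define $e_I$ by
$$w_Ie_I=\sum_{J\subsetneq I}|J|^s(g_{\hat J}-g_J)^p+\sum_{J\subseteq I}n_Jw_J+\int_I\rho\,d\nu .$$
We show that, after decreasing $g$, we may assume
$$e_I\lesssim g_I^{-1/\sigma}\qquad(I\in\mathcal T).\tag{8}$$

We have $e_I\ge\nu(I)/|I|$ and
$$e_I=n_I+2^{-s}\sum_{J\in\operatorname{ch}(I)}\big[(1-t_J)^p+t_J^pe_J\big].$$
In particular $e_J\le2e_{\hat J}$.

Define $\tilde g$ by $\tilde t_J=\gamma$ if $e_J\ge1$, and $\tilde t_J=t_J$ otherwise. Then $\tilde g\le g$. When $e_J\ge1$, the function $(1-t)^p+t^pe_J$ increases on $[\frac12,1]$. Therefore
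$$\tilde w_Ie_I\ge n_I\tilde w_I+\sum_{J\in\operatorname{ch}(I)}\big[|J|^s(\tilde g_I-\tilde g_J)^p+\tilde w_Je_J\big].$$
Iterate this down to generation $N$, use $\tilde w_Je_J\ge\tilde\rho_J\nu(J)$ there, and let $N\to\infty$. Monotone convergence gives $\tilde e_I\le e_I$.

If $e_J<1$, then $\tilde g_J^{1/\sigma}e_J\le1$. If $e_J\ge1$, then
$$\tilde g_J^{1/\sigma}e_J=\tfrac12\,\tilde g_{\hat J}^{1/\sigma}e_J\le\tilde g_{\hat J}^{1/\sigma}e_{\hat J}.$$
By induction, $\tilde g_J^{1/\sigma}e_J\le\max(1,e_{\mathbb T})$ for all $J$. So $\tilde g$ satisfies both (c) and (8). We rename it $g$.

### Step 2. A Hardy-type inequality

Put $\alpha=2+1/\sigma$ and
$$v_K=\frac1{|K|}\Big(\mu_K+\sum_{J\subseteq K}b_J|J|\Big),\qquad y_K=g_K^\alpha v_K .$$
We claim that
$$\sum_{K\subseteq R}|K|^sy_K^p\lesssim|R|^s\qquad(R\in\mathcal T).\tag{9}$$

For $\xi\in\mathcal T\sqcup\mathbb T$, write $\xi\le K$ if $\xi$ is a subarc or a point of $K$. Write $\rho_\xi=\rho(\xi)$ when $\xi$ is a point. Let $\omega$ be the measure on $\mathcal T\sqcup\mathbb T$ that gives the vertex $J$ mass $w_J(b_J^p+n_J)$ and equals $\rho\,d\nu$ on the circle. Note that $\rho_\xi<\infty$ for $\omega$-almost every $\xi$. Put
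$$S_K=\int_{\xi\le K}(\rho_K/\rho_\xi)^{1/2}\,d\omega(\xi).$$
Since $w_Jb_J^p\le|J|^s(g_{\hat J}-g_J)^p$, (8) gives
$$S_K\le\omega\{\xi\le K\}\le w_K(1+e_K)\lesssim w_K\,g_K^{-1/\sigma}.\tag{10}$$

Call $J$ *heavy* if $b_J>1-\sqrt\gamma$, and *light* otherwise. For $J\ne\mathbb T$,
$$g_J\le\sqrt\gamma\,g_{\hat J}\ \text{ if $J$ is heavy},\qquad\rho_J\ge\gamma^{-p/2}\rho_{\hat J}\ \text{ if $J$ is light}.\tag{11}$$
Write $v_K=v_K'+v_K''$, where $v_K''$ collects the terms $b_J|J|/|K|$ with $J$ light. On heavy arcs $b_J\lesssim b_J^p$, so
$$w_Kv'_K\lesssim\int_{\xi\le K}\frac{\rho_K}{\rho_\xi}\,d\omega\le S_K .$$
By (10), this also gives $v_K'\lesssim g_K^{-1/\sigma}$.

Let $\theta=1/(2p-2)$. By (11), the sum of $(\rho_K/\rho_J)^\theta$ over the light arcs with $\zeta\in J\subseteq K$ is bounded uniformly in $\zeta$. Averaging over $\zeta\in K$ gives
$$\sum_{J\subseteq K,\ J\text{ light}}\frac{|J|}{|K|}\Big(\frac{\rho_K}{\rho_J}\Big)^{\theta}\lesssim1 .$$
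Hölder's inequality then yields
$$w_K(v''_K)^p\lesssim w_K\sum_{J\subseteq K}\frac{|J|}{|K|}\,b_J^p\Big(\frac{\rho_J}{\rho_K}\Big)^{1/2}=\sum_{J\subseteq K}w_Jb_J^p\Big(\frac{\rho_K}{\rho_J}\Big)^{1/2}\le S_K .$$
Altogether $w_Kv_K^p\lesssim g_K^{-(p-1)/\sigma}S_K$, and hence
$$|K|^sy_K^p\lesssim g_K^{\,p+1/\sigma}S_K .$$

For each $\xi$ with $\rho_\xi<\infty$ we have
$$\sum_{K\ge\xi}g_K(\rho_K/\rho_\xi)^{1/2}\lesssim1 .$$
Indeed, both factors are at most $1$. By (11), the first is dominated by a geometric series over the heavy arcs, and the second by a geometric series over the light arcs. Tonelli's theorem and (10) now give
$$\sum_{K\subseteq R}|K|^sy_K^p\lesssim g_R^{1/\sigma}\sum_{K\subseteq R}g_KS_K\lesssim g_R^{1/\sigma}\,\omega\{\xi\le R\}\lesssim w_R\le|R|^s .$$
This proves (9). In particular $\sup_Ky_K<\infty$ and $\sum_Jb_J|J|<\infty$.

### Step 3. The outer function

Define
$$\Psi(z)=\sum_J\frac{b_J|J|}{1-\bar z_Jz}.$$
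The series converges locally uniformly. The real part of the $J$-th term is at least $b_J|J|^2/|1-\bar z_Jz|^2\ge0$. By monotone convergence, $\operatorname{Re}\Psi$ is the Poisson integral of a nonnegative integrable function. So for every $A>0$, the function $F=e^{-A\Psi}$ is outer and $|F|\le1$.

Let $z\in T_I$ and $K\in\mathcal N(I)$. Every $J\supseteq K$ lies in $\mathcal N(I)$, so $|1-\bar z_Jz|\lesssim|J|$. Since $\log(1/t)\le2(1-t)$ on $[\frac12,1]$,
$$\operatorname{Re}\Psi(z)\gtrsim\sum_{J\supseteq K}b_J\ge\frac12\log\frac1{g_K}.$$
We can therefore fix $A$ so that
$$|F(z)|\le g_K^\alpha\qquad(z\in T_I,\ K\in\mathcal N(I)).\tag{12}$$

Fix $\zeta\in E$ and $N$. If $z\in T_I$ is close enough to $\zeta$, then $I_N(\zeta)\in\mathcal N(I)$. Since $g(\zeta)=0$, (12) shows that $F(z)\to0$ as $z\to\zeta$.

Put $f=\Theta F$. We have the standard bounds
$$|\Theta'(z)|\le\sum_k\frac{1-|a_k|^2}{|1-\bar a_kz|^2}+2\int\frac{d\nu(\zeta)}{|1-\bar\zeta z|^2},\qquad|\Psi'(z)|\le\sum_J\frac{b_J|J|}{|1-\bar z_Jz|^2}.$$
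By (4), both are $\lesssim\sum_{K\in\mathcal N(I)}v_K/|K|$ on $T_I$. Now use $|f'|\le|F|(|\Theta'|+A|\Psi'|)$ and apply (12) to each term of this sum. We obtain
$$|I|\sup_{T_I}|f'|\lesssim(\mathsf Uy)_I .$$

Fix an arc $R$. Let $y^R$ be the restriction of $y$ to the subarcs of $R$ and of its neighbours of the same length. By (9), $\|y^R\|^p\lesssim|R|^s$. Since $y$ is bounded, $(\mathsf Uy)_I\le(\mathsf Uy^R)_I+C|I|/|R|$ for $I\subseteq R$. By Lemma 4, and because $p+s>1$,
$$\sum_{I\subseteq R}\int_{T_I}|f'|^p(1-|z|^2)^{p-2+s}\,dA\lesssim\|\mathsf Uy^R\|^p+\sum_{I\subseteq R}|I|^s\frac{|I|^p}{|R|^p}\lesssim|R|^s .$$
Thus $f\in Q^p_s$, which proves (d). Clearly (d) implies (a). ∎

## 5. The recursion

Given starting values $x_I\ge0$ on $\mathcal T_N$, put
$$\mathcal E^N(g)=\sum_{2^{-N}\le|J|<1}|J|^s(g_{\hat J}-g_J)^p+\sum_{|I|>2^{-N}}n_Iw_I+\sum_{I\in\mathcal T_N}x_Iw_I .$$

**Lemma 9.** *The solution of (1) satisfies $x_{\mathbb T}\approx\min_g\mathcal E^N(g)$, where the minimum is over admissible $g$. The constants depend only on $p$ and $s$.*

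*Proof.* The relation $2^{-s}t^p=\frac12(1+\kappa r^p)$ is a bijection between $r\in[0,1]$ and $t\in[\gamma,1]$. It gives $1-t^p=2^{s-1}\kappa(1-r^p)$. Hence
$$\phi(t):=2^{s-1}\kappa(1-r)^p\approx(1-t)^p.$$
The minimum formula for $\psi$ becomes
$$\tfrac12\big(x+\kappa\psi(x)\big)=\min_{\gamma\le t\le1}2^{-s}\big[\phi(t)+t^px\big].$$
So for every admissible $g$ and $|I|>2^{-N}$,
$$w_Ix_I\le n_Iw_I+\sum_{J\in\operatorname{ch}(I)}\big[|J|^sg_I^p\,\phi(t_J)+w_Jx_J\big],$$
with equality when each $t_J$ is the minimizer for $x_J$. Sum over $I$, and use $g_{\hat J}^p\,\phi(t_J)\approx(g_{\hat J}-g_J)^p$. ∎

**Proof that (c) implies (b).** Let $g$ be as in (c). Monotonicity of $\rho$ gives
$$w_I\frac{\mu_I}{|I|}\le\sum_{J\subseteq I}n_Jw_J+\int_I\rho\,d\nu .$$
The sequence $d_J=(g_{\hat J}-g_J)/g_I$ is a competitor for $c_I(E)$, so
$$w_Ic_I(E)\le\sum_{J\subsetneq I}|J|^s(g_{\hat J}-g_J)^p .$$
Hence $\mathcal E^N(g)\le\mathcal E(g)$ for the starting values $X^N_I$. Lemma 9 gives (b). ∎

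**Proof that (b) implies (c).** By Lemma 9 there are admissible $g^N$ with $\mathcal E^N(g^N)\le C_0$, where $C_0$ is independent of $N$. Pass to a subsequence converging at every arc. The limit $g$ is admissible, and the first two terms of $\mathcal E(g)$ are finite by Fatou's lemma. For $M\le N$,
$$\sum_{I\in\mathcal T_M}\rho^N_I\nu(I)\le\sum_{I\in\mathcal T_N}\rho^N_I\nu(I)\le C_0 .$$
Letting $N\to\infty$ and then $M\to\infty$ gives $\int\rho\,d\nu\le C_0$. Thus $\mathcal E(g)<\infty$.

It remains to treat $E$. Put $d^N_{\mathbb T}=0$, and $d^N_J=g^N_{\hat J}-g^N_J$ for $2^{-N}\le|J|<1$. Below each $I\in\mathcal T_N$, let $d^N$ be $g^N_I$ times a competitor for $c_I(E)$ whose cost is within $2^{-N}$ of the infimum. Then
$$\|d^N\|^p\le C_0+1,\qquad\sum_{J\ni\zeta}d^N_J\ge1\quad(\zeta\in E).$$
Along our subsequence, $d^N$ converges coordinatewise, hence weakly in $\ell^p_s$, to $d_J=g_{\hat J}-g_J$ (with $d_{\mathbb T}=0$).

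By Mazur's lemma there are convex combinations $\tilde d^k$ of the $d^N$ with $\|\tilde d^k-d\|\le2^{-k}$. Then $d^*=\sum_k|\tilde d^k-d|$ lies in $\ell^p_s$. For $\zeta\in E$ we have $\sum_{J\ni\zeta}\tilde d^k_J\ge1$ and $\sum_{J\ni\zeta}d_J=1-g(\zeta)$. Therefore
$$\sum_{J\ni\zeta}|\tilde d^k_J-d_J|\ge g(\zeta)\qquad\text{for every }k.$$
So either $g(\zeta)=0$ or $\sum_{J\ni\zeta}d^*_J=\infty$. Lemma 6 gives (c). This completes the proof of Theorem 2. ∎

**Proof of Theorem 1.** A zero set of $B_p(s)\subseteq H^1$ is a Blaschke sequence. Apply Theorem 2 to its Blaschke product, with $E=\emptyset$. Since (1) is monotone in the starting values, $x^N_{\mathbb T}\le X^N_{\mathbb T}$ is bounded.

Conversely, suppose that $x^N_{\mathbb T}$ is bounded. Lemma 9 and the same limiting argument give an admissible $g$ for which the first two terms of (3) are finite. Since $w_I\ge|I|$, the sequence $Z$ satisfies the Blaschke condition. Thus (c) holds for its Blaschke product. By (d), some bounded function in $Q^p_s\subseteq B_p(s)$ has zero sequence exactly $Z$.

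For $\mathcal D$ we have $\kappa=1$ and $\psi(x)=x/(1+x)$, which is the first rule in the theorem. ∎

## 6. Consequences

The numbers $x^N_I$ of Theorem 1 increase with $N$; denote their limits by $x_I$. Since $\psi$ is increasing and subadditive, $x_I$ is increasing and countably subadditive as a function of the data $(n_J)$. Also, $x_I$ depends only on the data on the subarcs of $I$, and in the same way for every $I$. For finite data, Lemma 9 gives $x_{\mathbb T}\approx\min_g\mathcal E(g)$.

We use the following test weight. Fix $k$ with $k/(k+1)\ge\gamma$. Given a rooted subtree of depth $N$, its *linear weight* equals $(N+k-j)/(N+k)$ on generation $j$ of the subtree, and has $t_J=1$ off the subtree. It is admissible.

### Proof of Corollary 3

Let $\kappa_i,\psi_i$ correspond to $(p_i,s_i)$. Suppose that for some $C\ge1$,
$$\kappa_2\psi_2(Cx)\le C\kappa_1\psi_1(x)\qquad(x\ge0).\tag{13}$$
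Induction in (1) shows that the second recursion is at most $C$ times the first. So $\mathcal Z(p_1,s_1)\subseteq\mathcal Z(p_2,s_2)$.

If $s_1=s_2$ and $p_1\le p_2$, the minimum formula for $\psi$ gives (13) with $C=1$. If $s_1<s_2$, then $\kappa_2<\kappa_1$. Since $\psi_1(x)/x\to1$ as $x\to0$, there is $x_0\in(0,1]$ with $\kappa_1\psi_1(x)\ge\kappa_2\min(x,x_0)$ for all $x$. Then (13) holds with $C=1/x_0$.

It remains to prove that these inclusions are strict for distinct pairs. When $s_1<s_2$ we can insert $(p_1+1,s_1)$ between the two pairs. So it suffices to treat $s_1=s_2=s$ and $p_1<p_2$.

Choose $\beta\in(p_1-1,p_2-1)$; constants may now depend on $\beta$. Build a subtree with $M_j$ arcs in generation $j$, starting from $M_0=1$. If $M_j<2^{js}(j+1)^\beta$, keep both children of each arc. Otherwise keep one child of each. The target sequence increases, and its successive ratios are eventually less than $2$. Hence
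$$\lambda_j:=2^{-js}M_j\approx(j+1)^\beta .$$
Let $Y_N$ consist of one point in each box of generation $N$ of this subtree.

For the exponent $p_2$, the linear weight gives $x_{\mathbb T}(Y_N)\lesssim N^{\beta+1-p_2}$, which tends to $0$.

For the exponent $p_1$, let $g$ be any admissible weight, and let $\bar g_j$ be its mean over generation $j$ of the subtree. The inequalities of Jensen and Hölder give
$$\mathcal E(g)\ge\sum_{j=1}^N\lambda_j(\bar g_{j-1}-\bar g_j)^{p_1}+\lambda_N\bar g_N^{\,p_1}\ge\Big(2\sum_{j\ge1}\lambda_j^{-1/(p_1-1)}\Big)^{1-p_1}>0 .$$
So $x_{\mathbb T}(Y_N)\ge c>0$ for all $N\ge1$.

Below each arc $I$, place a rescaled copy of the data of some $Y_N$ whose value for $p_2$ is at most $|I|^2$. Let $Z$ be the union of these copies. Since $\frac12(x+\kappa\psi(x))\le x$, subadditivity gives $x_{\mathbb T}(Z)\le\sum_I|I|^2<\infty$ for $p_2$. For $p_1$ we have $x_I(Z)\ge c$ on every arc, so (2) gives $x_{\mathbb T}(Z)=\infty$. Hence $Z\in\mathcal Z(p_2,s)\setminus\mathcal Z(p_1,s)$. ∎

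### Two series tests

Put $\eta(j)=2^{-js}$ if $s>0$, and $\eta(j)=(j+1)^{1-p}$ if $s=0$.

**Corollary 10.** (i) *A Blaschke sequence is a zero set for $B_p(s)$ if*
$$\sum_I|I|\,\min\Big\{1,\ \sum_{J\subseteq I}n_J\,\eta\Big(\log_2\frac{|I|}{|J|}\Big)\Big\}<\infty .$$

(ii) *If $\sum_I|I|\,c_I(E)=\infty$, then every $f\in B_p(s)$ with radial limit $0$ on $E$ vanishes identically.*

*Proof.* (i) A single point $j$ generations below $I$ gives $x_I\lesssim\eta(j)$. For $s>0$ this follows from $\psi(x)\le x$, and for $s=0$ from the linear weight on one branch. Now use subadditivity, the bound $\psi(x)\le\min(1,x)$, and (2).

(ii) Take $\Theta=1$. Put $d_J=1-r$ on a child $J$ of $I$, and put $r$ times a competitor for $c_J(E)$ below it. Optimizing over $r$ for each child gives
$$c_I(E)\le2^{-s}\sum_{J\in\operatorname{ch}(I)}\psi(c_J(E))\le\frac12\sum_{J\in\operatorname{ch}(I)}\big(c_J(E)+\kappa\psi(c_J(E))\big).$$
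By induction $X^N_I\ge c_I(E)$. Since $\psi(x)\approx x$ on $[0,2]$, (2) shows that $X^N_{\mathbb T}\to\infty$. ∎

Part (i) contains both classical sufficient conditions. Bounding the minimum by its second entry gives the Shapiro–Shields theorem, now for every $p$. Bounding it by $1$ on the arcs whose Carleson box meets $Z$ gives the Carleson set condition. Part (ii) is a uniqueness test of the kind found in [9, 14].

## References

1. N. Arcozzi, R. Rochberg, E. Sawyer, *Carleson measures for analytic Besov spaces*, Rev. Mat. Iberoamericana 18 (2002).
2. N. Arcozzi, R. Rochberg, E. Sawyer, B. Wick, *Potential theory on trees, graphs and Ahlfors-regular metric spaces*, Potential Anal. 41 (2014).
3. G. Bao, J. Pau, *Boundary multipliers of a family of Möbius invariant function spaces*, Ann. Acad. Sci. Fenn. Math. 41 (2016).
4. I. Benjamini, Y. Peres, *Random walks on a tree and capacity in the interval*, Ann. Inst. H. Poincaré Probab. Statist. 28 (1992).
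5. B. Böe, *A norm on the holomorphic Besov space*, Proc. Amer. Math. Soc. 131 (2003).
6. K. Bogdan, *On the zeros of functions with finite Dirichlet integral*, Kodai Math. J. 19 (1996).
7. A. Borichev, O. El-Fallah, K. Kellay, *Extremal functions and zero sets for the Dirichlet space*, arXiv:2608.14103 (2026).
8. L. Carleson, *On the zeros of functions with bounded Dirichlet integrals*, Math. Z. 56 (1952).
9. L. Carleson, *Sets of uniqueness for functions regular in the unit circle*, Acta Math. 87 (1952).
10. L. Carleson, *A representation formula for the Dirichlet integral*, Math. Z. 73 (1960).
11. K. Dyakonov, *Besov spaces and outer functions*, Michigan Math. J. 45 (1998).
12. O. El-Fallah, K. Kellay, J. Mashreghi, T. Ransford, *A Primer on the Dirichlet Space*, Cambridge University Press, 2014.
13. M. Hartz, S. Richter, *Inner factors of Dirichlet space functions*, arXiv:2512.17723 (2025).
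14. K. Kellay, *Poincaré type inequality for Dirichlet spaces and application to the uniqueness set*, Math. Scand. 108 (2011).
15. K. Kellay, J. Mashreghi, *On zero sets in the Dirichlet space*, J. Geom. Anal. 22 (2012).
16. P. Malliavin, *Sur l'analyse harmonique de certaines classes de séries de Taylor*, Symposia Mathematica XXII, Academic Press, 1977.
17. D. Marshall, C. Sundberg, *Interpolating sequences for the multipliers of the Dirichlet space*, preprint, 1994.
18. A. Nagel, W. Rudin, J. H. Shapiro, *Tangential boundary behavior of functions in Dirichlet-type spaces*, Ann. of Math. 116 (1982).
19. J. Pau, J. Á. Peláez, *On the zeros of functions in Dirichlet-type spaces*, Trans. Amer. Math. Soc. 363 (2011).
20. S. Richter, W. Ross, C. Sundberg, *Zeros of functions with finite Dirichlet integral*, Proc. Amer. Math. Soc. 132 (2004).
21. H. S. Shapiro, A. L. Shields, *On the zeros of functions with finite Dirichlet integral and some related function spaces*, Math. Z. 80 (1962).
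22. B. A. Taylor, D. L. Williams, *Zeros of Lipschitz functions analytic in the unit disc*, Michigan Math. J. 18 (1971).
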